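# Consistency thresholds for robust principal component analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** In robust principal component analysis, one must recover a low-rank matrix when some entries are missing and others are wrong. We determine the threshold for exact recovery, including its leading constant. Suppose that each entry of a $\mu$-incoherent $n\times n$ matrix of rank $r$ is observed with probability $p$, and that each observed entry is handed to an adversary with probability $\rho<1/2$. The threshold is
$$-\log\Big(1-p\big(\sqrt{1-\rho}-\sqrt\rho\big)^2\Big)=\frac{\mu r}{n}\log(nr).$$
Above it, principal component pursuit succeeds against every adversary. Below it, if $\mu$ is bounded away from one, every estimator fails. As in the planted bisection model, the only obstruction is a lost local majority vote. We also show that if the singular vectors are random and $p$ is constant, then principal component pursuit succeeds up to a rank proportional to $n$.

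## 1 Introduction

Robust principal component analysis asks for a low-rank matrix, given a copy in which an unknown set of entries has been altered. Chandrasekaran et al. [5] and Candès, Li, Ma and Wright [3] proposed to solve it by a convex program, now called principal component pursuit. The main theorem of [3] is that this program corrects a small constant fraction of randomly placed errors if the rank is at most $cn/(\mu\log^2n)$. Li [14] allowed most entries to be missing, and showed that $C\mu nr\log^2n$ observations suffice. The lower bound inherited from matrix completion [4] has only one logarithm. To our knowledge, the correct order has remained open, as have the constant and its dependence on the fraction of errors.

For the planted bisection model, questions of this kind were answered by Mossel, Neeman and Sly [16]. They proved that exact recovery is possible precisely when, with high probability, every vertex agrees with the majority of its neighbors. Their argument starts from an almost correct solution. Its errors are rare and hardly interact, so each one is decided by a local vote.

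We use this idea to find the sharp threshold for robust principal component analysis at every rank, and we show that principal component pursuit attains it.

## 2 Definitions and results

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $\|\cdot\|_1$, $\|\cdot\|_\infty$ for the entrywise norms. The letters $\alpha,\beta$ denote positions in an $n\times n$ matrix. The parameters $r\le n$, $\mu\ge1$ and $p$ may depend on $n$, and we put
$$\nu=\mu r/n .$$
An event holds a.a.s. if its probability tends to one.

**Definition 2.1 (Incoherence [3]).** Let $\mathcal M(n,r,\mu)$ be the set of real $n\times n$ matrices of rank at most $r$ whose reduced singular value decomposition $U\Sigma V^T$ satisfies
$$\max_i\|U^Te_i\|^2\le\nu,\qquad \max_j\|V^Te_j\|^2\le\nu, \tag{1}$$
$$\|UV^T\|_\infty^2\le\nu/n. \tag{2}$$

**Definition 2.2 (Corruption model).** Let the variables $\xi_\alpha$ be independent, equal to $1$, $-1$ and $0$ with probabilities $p(1-\rho)$, $p\rho$ and $1-p$. We call $\alpha$ *clean*, *corrupted* or *missing* accordingly. We observe the set $\Omega=\{\alpha:\xi_\alpha\neq0\}$ and numbers $\tilde M_\alpha$ for $\alpha\in\Omega$. At clean positions, $\tilde M_\alpha=M_\alpha$. The values at corrupted positions are chosen by an adversary who knows $M$ and $\xi$.

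**Definition 2.3 (Consistency).** An estimator is *consistent* if it returns $M$ with probability tending to one, uniformly over $M\in\mathcal M(n,r,\mu)$ and over adversaries.

*Principal component pursuit* with parameter $\lambda$ minimizes
$$\|X\|_*+\lambda\sum_{\alpha\in\Omega}|X_\alpha-\tilde M_\alpha|. \tag{3}$$
We say that it returns $M$ if $M$ is the unique minimizer. Define
$$I=I(p,\rho)=-\log\Big(1-p+2p\sqrt{\rho(1-\rho)}\Big).$$

**Theorem 2.4 (Threshold for consistency).** Fix $\rho\in(0,1/2)$ and $\epsilon\in(0,1)$.

(a) If $I\ge(1+\epsilon)\nu\log(nr)$, then principal component pursuit with $\lambda=(np)^{-1/2}(\log n)^{-1/4}$ is consistent.

(b) If $I\le(1-\epsilon)\nu\log(nr)$ and $\mu\ge1+\epsilon$, then there are a distribution on $\mathcal M(n,r,\mu)$ and an adversary for which every estimator returns $M$ with probability $o(1)$. This adversary fixes the false values before seeing $\xi$.

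The quantity $I$ has an interpretation in terms of votes.

**Definition 2.5 (Majority).** A matrix $H$ *has a majority* if $\sum_\alpha\xi_\alpha|H_\alpha|>0$. A set of positions has a majority if its indicator matrix does.

A set of $\ell$ positions fails to have a majority with probability roughly $e^{-\ell I}$. Incoherence allows $M$ to contain $nr$ free parameters, each visible in only about $1/\nu$ positions. All of these sets have majorities when $nr\,e^{-I/\nu}$ is small, and this is the condition in Theorem 2.4. The work lies in showing that nothing else goes wrong. Let
$$P^\perp H=(\mathrm{Id}-UU^T)H(\mathrm{Id}-VV^T),$$
and let $T$ be the kernel of $P^\perp$, which is the tangent space at $M$.

**Proposition 2.6.** Fix $\rho$ and $\epsilon$ as above. Assume (1) and $I\ge(1+\epsilon)\nu\log(nr)$. There is $c=c(\rho,\epsilon)>0$ such that, if $\Lambda/\sqrt{np}\to\infty$, then a.a.s.
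$$\sum_\alpha\xi_\alpha|H_\alpha|+\Lambda\|P^\perp H\|_*\ge cp\|H\|_1\qquad\text{for all }H. \tag{4}$$

In particular, every nonzero element of $T$ has a majority.

The logarithm in Theorem 2.4 comes from votes with few voters. It disappears for generic singular vectors.

**Theorem 2.7 (Linear rank).** Fix $p\in(0,1]$ and $\rho\in(0,1/2)$. There are $c_1,c_2>0$ with the following property. Let $r\le c_1n$, and let $U$ and $V$ be independent, uniformly random $n\times r$ matrices with orthonormal columns. Then a.a.s., for every positive diagonal $\Sigma$ and every adversary, principal component pursuit with $\lambda=c_2/\sqrt n$ returns $U\Sigma V^T$.

### 2.1 The method

The proof of Proposition 2.6 has three steps.

First, we corrupt a few more entries. This reduces (4) to an approximate inequality, with an error $o(p)$ in place of a margin $cp$. It corresponds to the observation in [16] that majorities come with a margin at almost no cost. The contraction principle then replaces the adversary by random signs.

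Second, we construct an approximate dual certificate by minimizing a strongly convex function. This is our almost correct solution.

Third, we show that if the certificate has a large error at some position, then a vote near that position has been lost. In [16], distant errors are harmless because the bad vertices are poorly connected. Here any two positions may interact. Instead, we show that the total nonlinear effect of the distant errors has mean zero and a small gradient.

### 2.2 Formulas in terms of $r$ and $p$

Suppose that $\mu$ is bounded away from one. If every entry is observed and $\mu=n^{o(1)}$, then the largest recoverable rank is
$$(1+o(1))\,\frac{n}{4\mu\log n}\,\log\frac1{4\rho(1-\rho)} .$$
If $\mu r\log n=o(n)$, then the critical number of observations is
$$(1+o(1))\,\frac{\mu nr\log(nr)}{(\sqrt{1-\rho}-\sqrt\rho)^2}.$$
The denominator is the analogue of $a+b-2\sqrt{ab}$ in the planted bisection threshold.

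### 2.3 Relation to prior work

Candès et al. [3] treated constant $p$ and small constant $\rho$, with $r\le cn/(\mu\log^2n)$. Ganesh et al. [10] allowed any fraction of errors below one when the errors have random signs, with the same order of rank. Chen et al. [7] allowed $p\to0$ at the cost of more logarithms. Li [14] obtained $p\ge C\nu\log^2n$ for small constant $\rho$. This is the best earlier bound that we know for general rank and a constant fraction of errors. In these results, the signs of the randomly placed errors are either random or fixed in advance. Theorem 2.4 removes a logarithm, identifies the constant, and lets the errors depend on the whole sample. Theorem 2.7 proves the linear growth of the rank that is suggested by the experiments in [3].

Errors in arbitrary locations are treated in [5, 12], and by a nonconvex method in [21]. There the permitted fraction of errors tends to zero as $\mu r$ grows. The method of [21] does achieve the order $n\log n$ when the rank, incoherence and condition number are bounded and $\rho$ is small.

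Chen [6] showed that, if planted clique is hard, then condition (2) cannot simply be dropped for efficient algorithms. Our proof shows that it can be weakened to $n\|UV^T\|_\infty^2=o(p)$, for a suitable $\lambda$.

### 2.4 Recent work without corruptions

When $\rho=0$ the problem is matrix completion. Ding and Chen [9] proved that $O(\mu nr\log(2\mu r)\log n)$ entries suffice for nuclear norm minimization. Hariri [11] and Yan et al. [20] recently reached the optimal order $\mu nr\log n$. These theorems do not need (2), and they concern observations that are all correct.

### 2.5 Other related work, and open problems

Combining the contraction principle with an orthogonal projection to control sampled $\ell_1$ norms is an idea of Talagrand [18]; see also Cohen and Peng [8]. The comparison of a fraction $\rho$ of errors with a fraction $2\rho$ of randomly signed errors appears, for fixed signs, in [3]. Our lower bound adapts the block matrices of Candès and Tao [4]. The repeated truncation in Section 6 is modelled on an algorithm of Lyubarskii and Vershynin [15].

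Unlike [16], we do not resolve the window $I=(1+o(1))\nu\log(nr)$. We also do not know the best constant $c_1$ in Theorem 2.7.

## 3 Majorities and the tangent space

We write $L=\log n$ and take $n$ large. The positive constants $c$ and $C$ may change from line to line, and may depend on any parameters that are fixed as $n\to\infty$. For a set $A$ of positions, $X_A=R_AX$ is the matrix $X$ with the entries outside $A$ set to zero. We write $\deg A$ for the largest number of positions of $A$ in a row or column. For a real random variable $f$, put $|f|_q=(\mathbb E|f|^q)^{1/q}$.

"W.h.p." means with probability $1-O(n^{-7})$. Each concentration bound that we use to prove such a statement, including Markov's inequality for the moment of order $L$, can be made to fail with probability $O(n^{-10})$. We never combine more than $n^3$ of them.

### 3.1 A single vote

Put $t=\frac12\log\frac{1-\rho}\rho$. Then $\mathbb Ee^{-t\xi_\alpha}=e^{-I}$, and $cp\le I\le Cp$. The following estimate is proved in Section 7.

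**Lemma 3.1.** The probability that a given set of $\ell$ positions has no majority lies between $\frac14e^{-\ell I-2t\sqrt{\ell p}}$ and $e^{-\ell I}$.

### 3.2 The tangent space

Let $P$ be the orthogonal projection onto $T$. Let $\phi_\alpha$ be the image under $P$ of the matrix unit at $\alpha$. Then $Y_\alpha=\langle Y,\phi_\alpha\rangle$ for $Y\in T$, and $\sum_\alpha\phi_\alpha\otimes\phi_\alpha=P$. If $\alpha=(i,j)$, the entry of $\phi_\alpha$ at $(i',j')$ is
$$(UU^T)_{ii'}1_{j=j'}+1_{i=i'}(VV^T)_{jj'}-(UU^T)_{ii'}(VV^T)_{jj'}. \tag{5}$$
Hence (1) gives
$$\|\phi_\alpha\|_F^2=(\phi_\alpha)_\alpha\le2\nu,\qquad|(\phi_\alpha)_\beta|\le\nu\ \ (\beta\ne\alpha),\qquad\sum_\alpha\|\phi_\alpha\|_F^2=\dim T\le2nr. \tag{6}$$

### 3.3 Concentration and comparison

Let $G$ and $G'$ be independent $n\times n$ matrices of independent standard Gaussians. Besides Gaussian concentration for Lipschitz functions, we use four published results.

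**(C1) Matrix Chernoff bound [19].** Let $X_i$ be independent positive semidefinite $d\times d$ matrices with $\|X_i\|\le R$ and $\|\sum\mathbb EX_i\|\le m$. For $u\ge m$, we have $\Pr(\|\sum X_i\|\ge u)\le d(em/u)^{u/R}$.

**(C2) Talagrand's inequality [2].** Let $W$ be a sum of independent centered Euclidean vectors of length at most $R$. Suppose that the covariance of $W$ has norm at most $v$. Then $\|W\|\le C(\mathbb E\|W\|+\sqrt{vu}+Ru)$ with probability at least $1-e^{-u}$.

**(C3) Sparse Gaussian matrices [1].** For every set $A$ of positions, $\mathbb E\|G_A\|\le C(\sqrt{\deg A}+\sqrt L)$.

**(C4) The Maurey–Pisier inequality [17].** If $F$ is a Lipschitz map between Euclidean spaces, $\mathbb EF(G)=0$, and $\Psi$ is convex, then $\mathbb E\Psi(F(G))\le\mathbb E\Psi(\frac\pi2F'(G)G')$.

**Lemma 3.2.** Let $F$ be an odd map from matrices to matrices that is $1$-Lipschitz in the Frobenius norm. Suppose that, almost everywhere, the range of $F'(G)$ is supported on a set $A(G)$ of positions. For $q\ge2$, every linear map $\mathcal A$ on matrices, and every matrix $X$:

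1. $\big|\,\|\mathcal AF(G)\|_F\big|_q\le C(\|\mathcal A\|_{HS}+\sqrt q\,\|\mathcal A\|)$;
2. $|\langle X,F(G)\rangle|_q\le C\sqrt q\,\big|\,\|X_{A(G)}\|_F\big|_q$;
3. $\mathbb E\|F(G)\|\le C(\mathbb E\sqrt{\deg A(G)}+\sqrt L)$.

Here $\|\cdot\|_{HS}$ is the Hilbert–Schmidt norm, and $C$ is universal.

*Proof.* Since $F$ is odd, it has mean zero. Given $G$, the matrix $F'(G)G'$ is a centered Gaussian with covariance at most $R_{A(G)}$. Adding an independent centered Gaussian gives it the law of $G'_{A(G)}$. By (C4) and Jensen's inequality,
$$\mathbb E\Psi(F(G))\le\mathbb E\Psi\big(\tfrac\pi2G'_{A(G)}\big)$$
for every convex $\Psi$. The second claim follows at once, and the third follows from (C3). For the first, enlarge $A(G)$ to all positions and apply Gaussian concentration to $\|\mathcal AG'\|_F$. ∎

We also need a standard form of the contraction principle.

**Lemma 3.3.** Let $\zeta_i$ be independent uniform signs, and let $f$ be a bounded function on a bounded subset of $\mathbb R^m$. Then
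$$\mathbb E\sup_x\Big[f(x)+\sum_i\zeta_i|x_i|\Big]\le\mathbb E\sup_x\Big[f(x)+\sum_i\zeta_ix_i\Big].$$

*Proof.* We remove the absolute values one at a time, conditioning on the other signs and absorbing their terms into $f$. For one coordinate, the left side is
$$\tfrac12\sup_{x,x'}\big[f(x)+f(x')+|x_1|-|x_1'|\big]\le\tfrac12\sup_{x,x'}\big[f(x)+f(x')+|x_1-x_1'|\big].$$
By symmetry in $x$ and $x'$, the last absolute value may be dropped. This gives the right side. ∎

## 4 Sufficient condition for consistency

We first explain why Proposition 2.6 is enough.

*Proof of Theorem 2.4(a).* Replace $M$ by $M+H$ in (3). The term of the sum at a clean position increases by $|H_\alpha|$, and the term at a corrupted position decreases by at most $|H_\alpha|$. By the subgradient inequality for the nuclear norm, the objective increases by at least
$$\langle UV^T,H\rangle+\|P^\perp H\|_*+\lambda\sum_\alpha\xi_\alpha|H_\alpha|. \tag{7}$$
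Take $\Lambda=1/\lambda$ in (4). Then (7) is at least $(c\lambda p-\|UV^T\|_\infty)\|H\|_1$. We have $\lambda p=\sqrt{p/n}\,L^{-1/4}$, while $\|UV^T\|_\infty\le\sqrt{\nu/n}\le C\sqrt{p/n}\,L^{-1/2}$. So (7) is positive for all $H\ne0$. The event (4) does not involve the adversary. ∎

The rest of this section proves Proposition 2.6. Increasing $\nu$ preserves (1), so we may assume that $I=(1+\epsilon)\nu\log(nr)$. Then
$$c\nu L\le p\le C\nu L,\qquad 1/n\le\nu\le C/L. \tag{8}$$

### 4.1 The sprinkling step

Fix a small $\gamma\in(0,1/2)$. Independently at each position, set $\xi'_\alpha=-1$ with probability $\gamma p$, and otherwise set $\xi'_\alpha=\xi_\alpha$. Put $a=\mathbb E\xi'_\alpha$ and $b=2\Pr(\xi'_\alpha=-1)$. For small $\gamma$, we have $cp\le a\le p$ and $a+b\le2p$.

We can also generate $\xi'$ as follows. Put each position in a set $\Gamma$ with probability $a$, in a set $\Delta$ with probability $b$, and otherwise in neither. Let $\xi'$ equal $1$ on $\Gamma$, $-\operatorname{sgn}G_\alpha$ on $\Delta$, and $0$ elsewhere.

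Let $\chi(x)=\max\{-1,\min\{1,x\}\}$. Put $\psi(x)=\chi(x/\kappa)/\mathbb E|\chi(G_\alpha/\kappa)|$, where the constant $\kappa$ is so small that $|\psi|\le1+\gamma$. Define a matrix $N$ by $N_\alpha=\psi(G_\alpha)1_{\alpha\in\Delta}$, and let
$$\mathcal D=\max_{\|H\|_1\le1}\Big[\langle N,H\rangle-\|H_\Gamma\|_1-\tfrac\Lambda2\|P^\perp H\|_*\Big].$$

**Lemma 4.1.** If $\mathbb E\mathcal D=o(p)$, then (4) holds a.a.s. with $c=\gamma/2$.

*Proof.* Let
$$\mathcal D'=\max_{\|H\|_1\le1}\Big[-\sum_\alpha\xi'_\alpha|H_\alpha|-\tfrac\Lambda2\|P^\perp H\|_*\Big]\ge0.$$
Given $\Gamma$ and $\Delta$, Lemma 3.3 removes the absolute values on $\Delta$. Since $\mathbb E[\psi(G_\alpha)\mid\operatorname{sgn}G_\alpha]=\operatorname{sgn}G_\alpha$, Jensen's inequality then gives $\mathbb E\mathcal D'\le\mathbb E\mathcal D$. By Markov's inequality, $\mathbb E[\mathcal D'\mid\xi]\le\gamma p/2$ a.a.s.

Now $\mathbb E[\xi'_\alpha\mid\xi]=(1-\gamma p)\xi_\alpha-\gamma p$. So on this event, every $H$ with $\|H\|_1=1$ satisfies
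$$\gamma p-(1-\gamma p)\sum_\alpha\xi_\alpha|H_\alpha|-\tfrac\Lambda2\|P^\perp H\|_*\le\gamma p/2 .$$
Rearrange and divide by $1-\gamma p\in[\frac12,1]$. ∎

To choose $\gamma$, consider the moment generating function
$$m(s)=1-a(1-e^{-s})+b\big(\cosh((1+\gamma)s)-1\big).$$
We have $m(t)\le\mathbb Ee^{-t\xi'_\alpha}+C\gamma p\le e^{-I}+C\gamma p$, with $C$ depending only on $\rho$. Put $J=(1+\epsilon/2)\nu\log(nr)$, and fix $\gamma$ so small that $m(t)\le e^{-J}$. Since $\log m$ is convex and vanishes at zero,
$$m(s)\le e^{-Js/t}\qquad(0\le s\le t). \tag{9}$$

We will use a smoothed version of the vote in Definition 2.5. For $\eta>0$, a set $B$ of positions and $Y\in T$, define
$$\Phi_B(Y)=\sum_{\beta\in B\cap\Gamma}Y_\beta\,\chi(Y_\beta/\eta)+\frac a\eta\|Y_{B^c}\|_F^2-\langle N,Y\rangle .$$
The next lemma says that no such vote is much easier to lose than a vote among $1/\nu$ equal voters. It is proved in Section 7.

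**Lemma 4.2.** For every $\tau>0$ there is $\eta>0$ such that, for all large $n$, every fixed $B$ and every fixed $Y\in T$ with $\|Y\|_\infty\ge\tau$,
$$\Pr(\Phi_B(Y)\le0)\le(nr)^{-1-\epsilon/3}.$$

We fix $\tau>0$ and the corresponding $\eta$. Our goal is to show that $\mathbb E\mathcal D\le(2\tau+o(1))p$.

### 4.2 The approximate certificate

Let $h$ be the even convex function with $h(0)=0$ and $h'(x)=\chi(x/\eta)$. Let $Z$ be the minimizer over $T$ of
$$\sum_{\alpha\in\Gamma}h(Z_\alpha)-\langle N,Z\rangle+\frac p2\|Z\|_F^2,$$
and put $D_\alpha=\chi(Z_\alpha/\eta)1_{\alpha\in\Gamma}$. The first-order condition is
$$P(N-D)=pZ. \tag{10}$$
Thus $D$ is supported on $\Gamma$, is bounded by one, and cancels $N$ on $T$ up to the error $pZ$.

By (C1), (6) and (8), with probability $1-O(n^{-10})$ we have
$$\deg(\Gamma\cup\Delta)\le Cnp,\qquad\|Y_{\Gamma\cup\Delta}\|_F^2\le Cp\|Y\|_F^2\ \text{ for all }Y\in T. \tag{11}$$
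Every use of Lemma 3.2 in this section is conditional on sets $\Gamma,\Delta$ that satisfy (11).

**Lemma 4.3.** Given such $\Gamma$ and $\Delta$, the matrices $\sqrt p\,Z$, $Z_\Gamma$, $D$, $N$ and $PN/\sqrt p$ are odd, $C$-Lipschitz functions of $G$. Moreover, w.h.p.,
$$\|N-D\|\le C\sqrt{np},\qquad Z_\alpha^2\le C\|\phi_\alpha\|_F^2/\nu\ \text{ for all }\alpha. \tag{12}$$

*Proof.* The objective is unchanged when $G$ and $Z$ both change sign, so the maps are odd. The map $N$ is Lipschitz because $\psi$ is. For two values of $G$, subtracting the equations (10) gives
$$\langle D-\hat D,Z-\hat Z\rangle+p\|Z-\hat Z\|_F^2=\langle N-\hat N,Z-\hat Z\rangle .$$
The first term is nonnegative because $\chi$ is nondecreasing. By (11), the right side is at most $C\sqrt p\,\|N-\hat N\|_F\|Z-\hat Z\|_F$. This proves the claim for $\sqrt p\,Z$. The claims for $Z_\Gamma$, $D$ and $PN/\sqrt p$ then follow from (11).

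The bound on $\|N-D\|$ follows from Lemma 3.2(3) and Gaussian concentration, since $np\ge cL$. The bound on $Z_\alpha=\langle Z,\phi_\alpha\rangle$ follows from Lemma 3.2(2) with $q=L$. ∎

### 4.3 The localization step

**Proposition 4.4.** For all large $n$ and every position $\alpha$,
$$\Pr(|Z_\alpha|>\tau)\le(nr)^{-1-\epsilon/4}.$$

We begin with the effect of distant errors. When tested against a matrix with small entries, $D$ behaves like a fixed multiple of $Z$. Put $K=\lfloor\sqrt{\log L}\rfloor$ and $\theta=1/K$. All $o(\cdot)$ terms below are uniform.

**Lemma 4.5.** Let $X$ be a fixed matrix with $\|X\|_F^2\le1/\nu$ and $\|X\|_\infty\le\theta$. With probability $1-O(n^{-10})$,
$$\langle D-\tfrac a\eta Z,X\rangle=o(L).$$

*Proof.* Write $D-\frac a\eta Z=\frac1\eta(Z_\Gamma-aZ)+F$, where $F=D-Z_\Gamma/\eta$.

For the first part, we have $\langle Z_\Gamma-aZ,X\rangle=\langle Z,W\rangle$, where
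$$W=\sum_\beta(1_{\beta\in\Gamma}-a)X_\beta\phi_\beta .$$
By (6), $\mathbb E\|W\|_F^2\le2p$ and each summand has length at most $\theta\sqrt{2\nu}$. The covariance of $W$ has norm at most $p\theta^2$. So (C2) gives
$$\|W\|_F\le C\big(\sqrt p+\theta\sqrt{pL}+\theta\sqrt\nu L\big)=o(\sqrt{pL}).$$
Since $W$ depends only on $\Gamma$, Lemma 3.2(2) gives $|\langle Z,W\rangle|\le C\sqrt{L/p}\,\|W\|_F=o(L)$.

The map $F$ is odd and $C$-Lipschitz. Its entry at $\beta$ vanishes in a neighborhood of $G$ unless $\beta$ lies in
$$A(G)=\{\beta\in\Gamma:|Z_\beta|\ge\eta\}.$$
Let $\mathcal AY$ be the entrywise product of $X_\Gamma$ and $PY$. Then $\|X_{A(G)}\|_F\le\|\mathcal AZ\|_F/\eta$. By (11), $\|\mathcal A\|\le C\theta\sqrt p$. By the scalar case of (C1), we may assume that $\|X_\Gamma\|_F^2\le CL$, and so $\|\mathcal A\|_{HS}^2\le2\nu\|X_\Gamma\|_F^2\le Cp$. Parts 2 and 1 of Lemma 3.2 now give
$$|\langle F,X\rangle|_L\le C\sqrt L\,\big|\,\|\mathcal AZ\|_F\big|_L\le C\sqrt L\,(1+\theta\sqrt L)=o(L).$$
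Markov's inequality finishes the proof. ∎

*Proof of Proposition 4.4.* We construct deterministic neighborhoods $B_k$ of $\alpha$ and subspaces $S_k\subset T$. Let $B_0=\{\alpha\}$. Given $B_k$, let $S_k$ be spanned by $\phi_\alpha$ and by the eigenvectors of $PR_{B_k}P$ with eigenvalue at least $\theta^2$. Let $\Pi_k$ be the orthogonal projection onto $S_k$, and set
$$B_{k+1}=B_k\cup\{\beta:\|\Pi_k\phi_\beta\|_F^2>\theta^2\nu\}.$$
By construction,
$$\|R_{B_k}(P-\Pi_k)\|\le\theta,\qquad|Y_\beta|\le\theta\sqrt\nu\,\|Y\|_F\ \text{ for }Y\in S_k,\ \beta\notin B_{k+1}. \tag{13}$$

These objects are small. Put $u_k=1+\nu|B_k|$. The trace of $PR_{B_k}P$ is at most $2\nu|B_k|$, so $\dim S_k\le2u_k/\theta^2$. Also $\sum_\beta\|\Pi_k\phi_\beta\|_F^2=\dim S_k$, so $u_{k+1}\le3u_k/\theta^4$. Therefore
$$u_k\le L^{o(1)},\qquad\dim S_k\le L^{o(1)}\qquad(k\le K). \tag{14}$$

Write $[X]^2=p\|X\|_F^2+\|X_\Gamma\|_F^2$. By (11), $[Y]^2\le Cp\|Y\|_F^2$ for $Y\in T$. We claim that w.h.p. the following hold for all $k<K$:

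- (i) $\|\Pi_kZ\|_F^2\le C/\nu$ and $\|\Pi_kN\|_F^2\le CpL$;
- (ii) $[Z_{B_K}]^2\le CL$;
- (iii) $[(Z-\Pi_kZ)_{B_k}]^2=o(L)$;
- (iv) $|\langle D-\frac a\eta Z,Y_{B_{k+1}^c}\rangle|\le o(L)\sqrt\nu\,\|Y\|_F$ for all $Y\in S_k$.

Claims (i)–(iii) are applications of Lemma 3.2(1) with $q=L$, using Lemma 4.3 and (8). For (i), note that $\|\Pi_k\|_{HS}^2\le L$.

For (ii), the map $R_{B_K}P$ has norm at most one and squared Hilbert–Schmidt norm at most $2\nu|B_K|=o(L)$. By (C1), w.h.p. $|B_K\cap\Gamma|\le C(p|B_K|+L)$. The map $R_{B_K\cap\Gamma}P$ then has squared Hilbert–Schmidt norm $o(pL)$, and its squared norm is at most $Cp$ by (11).

For (iii), the same Hilbert–Schmidt bounds apply. In view of (13), it remains to check that $\|R_{B_k\cap\Gamma}(P-\Pi_k)\|^2=o(p)$. This quantity is the norm of a sum of independent positive operators of norm at most $2\nu$, and the mean of the sum has norm at most $p\theta^2$. By (C1), it exceeds $p/\sqrt{\log K}$ with probability at most $n^2\exp(-cL\sqrt{\log K})$.

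For (iv), take a $\frac12$-net of the unit ball of $S_k$. It has at most $5^{\dim S_k}=n^{o(1)}$ points. For each of its points $Y$, (13) lets us apply Lemma 4.5 to $\nu^{-1/2}Y_{B^c_{k+1}}$. Linearity extends the bound to all of $S_k$.

Now assume (11) and (i)–(iv), and suppose that $|Z_\alpha|>\tau$. By (ii), there is $k<K$ for which the shell $E=B_{k+1}\setminus B_k$ satisfies $[Z_E]^2\le CL/K=o(L)$. Put $B=B_k$ and $Y=\Pi_kZ$. Then $[Y]^2\le CL$. Since $\phi_\alpha\in S_k$, we have $Y_\alpha=Z_\alpha$, and so $\|Y\|_F^2\ge\tau^2/(2\nu)$. Taking the inner product of (10) with $Y$ gives
$$\langle D,Y\rangle-\langle N,Y\rangle=-p\|Y\|_F^2\le-cL. \tag{15}$$

We compare the left side with $\Phi_B(Y)$. Inside $B$, (iii) and the Cauchy–Schwarz inequality give
$$\langle D,Y_B\rangle=\sum_{\beta\in B\cap\Gamma}Y_\beta\,\chi(Y_\beta/\eta)+o(L).$$
On the shell, both $|\langle D,Y_E\rangle|$ and $a|\langle Z,Y_E\rangle|$ are at most $C[Z_E][Y]=o(L)$. Together with (iv), this gives
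$$\langle D,Y_{B^c}\rangle=\tfrac a\eta\langle Z,Y_{B^c}\rangle+o(L).$$
Finally, $Z-Y$ is orthogonal to $Y$, so (iii) gives
$$a\langle Z-Y,Y_{B^c}\rangle=-a\langle Z-Y,Y_B\rangle=o(L).$$
Hence the left side of (15) equals $\Phi_B(Y)+o(L)$, and $\Phi_B(Y)\le-cL$.

It remains to replace $Y$ by a deterministic matrix. For each $k$, fix a $\theta\nu^{-1/2}$-net inside the set
$$\{Y'\in S_k:\|Y'\|_F^2\le C/\nu,\ |Y'_\alpha|\ge\tau\}.$$
By (14), the nets can be chosen to have $n^{o(1)}$ points in total. If $Y'$ is the net point nearest to $Y$, then
$$|\Phi_B(Y)-\Phi_B(Y')|\le C[Y-Y']\big([Y]+[Y']\big)+\|\Pi_kN\|_F\|Y-Y'\|_F\le C\theta L.$$
So $\Phi_{B_k}(Y')\le0$. By Lemma 4.2 and a union bound over $k$ and $Y'$,
$$\Pr(|Z_\alpha|>\tau)\le O(n^{-7})+n^{o(1)}(nr)^{-1-\epsilon/3}\le(nr)^{-1-\epsilon/4}.\qquad∎$$

### 4.4 The clean-up step

A union bound over all $n^2$ positions would be too expensive. Instead we weight each position by $\|\phi_\alpha\|_F^2$, since these weights sum to at most $2nr$.

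*Proof of Proposition 2.6.* Let $A=\{\alpha:|Z_\alpha|>\tau\}$. By Proposition 4.4 and (6),
$$\mathbb E\sum_{\alpha\in A}\|\phi_\alpha\|_F^2\le2(nr)^{-\epsilon/4}.$$
Together with (12), this shows that a.a.s. $\|Z_A\|_F=o(\nu^{-1/2})$.

Let $\|H\|_1\le1$. Since $\langle D,H\rangle\le\|H_\Gamma\|_1$, equation (10) gives
$$\langle N,H\rangle-\|H_\Gamma\|_1\le\langle N-D,H\rangle\le p\langle Z,H\rangle+\|N-D\|\,\|P^\perp H\|_*. \tag{16}$$
By (6), $\|H\|_F\le\sqrt{2\nu}+\|P^\perp H\|_*$. Hence a.a.s., for all such $H$,
$$p\langle Z,H\rangle\le p\tau+p\|Z_A\|_F\|H\|_F\le2p\tau+\sqrt{np}\,\|P^\perp H\|_*,$$
where we used $\nu\ge1/n$. Since $\Lambda/\sqrt{np}\to\infty$, we get $\mathcal D\le2p\tau$ a.a.s.

To pass to the expectation, note that (12) and (16) give $\mathcal D\le p\|Z\|_\infty\le Cp$ w.h.p., and that $\mathcal D\le\|N\|_\infty\le2$ always. Thus $\mathbb E\mathcal D\le(2\tau+o(1))p$. The variable $\mathcal D$ does not depend on $\tau$ or $\eta$, so $\mathbb E\mathcal D=o(p)$. Now apply Lemma 4.1. ∎

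## 5 Necessary condition for consistency

We construct incoherent matrices that hide $nr$ independent signs, each of which is seen through a single vote.

*Proof of Theorem 2.4(b).* We may assume that $\nu\le L^{-1/2}$. Otherwise, replace $\nu$ by $L^{-1/2}$, and then replace $r$ by $\min\{r,\lfloor\nu n/(1+\epsilon)\rfloor\}$. This shrinks the class of matrices, and it preserves the hypotheses because $I$ is bounded.

Let $\ell=\lceil(1+\epsilon/2)/\nu\rceil$. Since $\mu\ge1+\epsilon$ and $r=o(n)$, we have $r\ell\le n$. Choose $r$ disjoint blocks of $\ell$ column indices. Let $W$ be the $n\times r$ matrix whose columns are the normalized indicators of the blocks.

By Paley's construction and the prime number theorem for primes congruent to $3$ modulo $4$, there is a Hadamard matrix of some order $n'\le n$ with $n'/n\to1$. Normalize $r$ of its columns and pad them with zeros to get an $n\times r$ matrix $Q$. For uniformly random $\sigma\in\{\pm1\}^{n\times r}$, let
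$$M_\sigma=(Q+n^{-3}\sigma)W^T .$$
The polar factor $Q_\sigma$ of $Q+n^{-3}\sigma$ is within $O(n^{-2})$ of $Q$ in operator norm. Its entries are therefore at most $(1+o(1))n^{-1/2}$ in absolute value. The singular vectors of $M_\sigma$ satisfy
$$UU^T=Q_\sigma Q_\sigma^T,\qquad VV^T=WW^T,\qquad UV^T=Q_\sigma W^T.$$
So the three quantities in (1) and (2) are at most $(1+o(1))r/n$, $1/\ell$ and $(1+o(1))/(n\ell)$. Hence $M_\sigma\in\mathcal M(n,r,\mu)$.

The adversary reports the entry of $M_{-\sigma}$ at each corrupted position. An observation in row $i$ and block $k$ then reveals $\sigma_{ik}$, flipped with probability $\rho$. These $nr$ experiments are independent. The estimator with the largest probability of success takes a majority vote in each of them. Let $\pi$ be the probability that $\ell$ positions have no majority. Allowing for ties, each vote is wrong with probability at least $\pi/2$. So no estimator succeeds with probability more than $(1-\pi/2)^{nr}$.

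For large $n$, we have $\ell I\le(1-\epsilon/2)\log(nr)$ and $\ell p\le CL$. Lemma 3.1 gives $nr\pi\to\infty$. ∎

## 6 Random singular vectors

We now prove Theorem 2.7. In this section $\nu$ is a small constant, $c_1=\nu/2$ and $d=\lceil\nu n/2\rceil$. Let $\bar U,\bar V$ be uniformly random $n\times d$ matrices with orthonormal columns. Let $O_1,O_2$ be uniformly random $d\times d$ orthogonal matrices, with all four matrices independent. We may take $U$ and $V$ to be the first $r$ columns of $\bar UO_1$ and $\bar VO_2$.

From now on, $P$, $P^\perp$ and $\phi_\alpha$ are defined using $\bar U$ and $\bar V$. This can only decrease $\|P^\perp H\|_*$, so it still suffices to show that (7) is positive for all $H\ne0$.

By concentration on the sphere, a.a.s. the diagonal entries of $\bar U\bar U^T$ and $\bar V\bar V^T$ are at most $\nu$, and their other entries are at most $n^{-1/3}$ in absolute value. We condition on such $\bar U$ and $\bar V$. By (5), $\|\phi_\alpha\|_F^2\le2\nu$, and $|(\phi_\alpha)_\beta|\le n^{-1/3}$ for $\beta\neq\alpha$. So every other position is distant from $\alpha$, and the argument of Lemma 4.5 can be iterated.

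**Lemma 6.1.** There are universal constants $c_0,C>0$ with the following property. Let $\nu\le c_0$, and let $s,\tau>0$ be constants with $s\sqrt\nu\le c_0\tau^2$. Let $X$ be the image of $G$ under a fixed orthogonal projection, and suppose that its entries have variance at most $s^2$. Then w.h.p., for all $H$,
$$\langle X,H\rangle\le3\tau\|H\|_1+C(s/\tau)^2\sqrt n\,\|P^\perp H\|_* .$$

*Proof.* Put $\tau_k=2^{-k}\tau$ and $k_*=\lceil\log_2L\rceil$. Starting from $X^0=X$, define
$$W^k_\alpha=\operatorname{sgn}(X^k_\alpha)\,(|X^k_\alpha|-\tau_k)_+,\qquad X^{k+1}=PW^k.$$
These are odd, $1$-Lipschitz functions of $G$, and
$$X=\sum_{k<k_*}(X^k-W^k)+X^{k_*}+\sum_{k<k_*}P^\perp W^k. \tag{17}$$
The entries of the first sum are bounded by $2\tau$.

The derivative of $W^k$ is supported on $A_k=\{\alpha:|X^k_\alpha|\ge\tau_k\}$. Put $x_k=\max_\alpha|X^k_\alpha|_4/\tau_k$. We have
$$1_{\alpha\in A_k}\le(2|X^k_\alpha|/\tau_k-1)_+\le(X^k_\alpha/\tau_k)^2 .$$
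Multiply the middle expression entrywise by a fixed matrix $w$, and take the Frobenius norm. The result has mean at most $\|w\|_Fx_k^2$, and it is a $2\|w\|_\infty/\tau_k$-Lipschitz function of $G$. Gaussian concentration gives
$$\big|\,\|w_{A_k}\|_F\big|_q\le\|w\|_F\,x_k^2+C\sqrt q\,\|w\|_\infty/\tau_k. \tag{18}$$

Let $w$ be $\phi_\alpha$ with its entry at $\alpha$ set to zero. Then $X^{k+1}_\alpha=(\phi_\alpha)_\alpha W^k_\alpha+\langle w,W^k\rangle$. For $2\le q\le L$ and $k<k_*$, Lemma 3.2(2) and (18) give
$$|X^{k+1}_\alpha|_q\le2\nu|X^k_\alpha|_q+C\sqrt{q\nu}\,x_k^2+n^{-1/4}. \tag{19}$$
For $q=4$ this implies
$$x_{k+1}\le4\nu x_k+C2^k\sqrt\nu\,x_k^2/\tau+n^{-1/5}.$$
If $c_0$ is small, induction gives $x_k\le4^{-k}\cdot2s/\tau$ for $k\le k_*$. Using this in (19) with $q=L$ gives $|X^k_\alpha|_L=O(16^{-k}\sqrt L)$. So w.h.p. $\|X^{k_*}\|_\infty\le\tau$.

Finally, apply (18) with $q=L$ to the indicator of each row and each column. Since $(2n)^{1/L}$ is bounded,
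$$\mathbb E\sqrt{\deg A_k}\le C\big(\sqrt n\,x_k^2+\sqrt L/\tau_k\big).$$
By Lemma 3.2(3) and Gaussian concentration, w.h.p. $\sum_{k<k_*}\|W^k\|\le C(s/\tau)^2\sqrt n$. Take the inner product of (17) with $H$. ∎

*Proof of Theorem 2.7.* Put $\bar a=\mathbb E\xi_\alpha=p(1-2\rho)$ and $\lambda=c_2/\sqrt n$. Consider the norm
$$\mathcal N(H)=\|P^\perp H\|_*+\lambda\bar a\|H\|_1$$
and its dual $\mathcal N^*$. The quantity (7) is at least $(1-f_1-f_2)\mathcal N(H)$, where
$$f_1=\sup_{\mathcal N(H)\le1}\lambda\Big|\sum_\alpha(\xi_\alpha-\bar a)|H_\alpha|\Big|,\qquad f_2=\mathcal N^*(UV^T).$$
Let $\Psi(x)=(x-\frac14)_+$. It suffices to show that $\mathbb E\Psi(f_1)$ and $\mathbb E\Psi(f_2)$ tend to zero. We compare both with Gaussian quantities.

For $f_1$, symmetrization and Jensen's inequality replace $\xi_\alpha-\bar a$ by $2\zeta_\alpha$, where the $\zeta_\alpha$ are independent uniform signs. By [13, Theorem 4.12], for a convex nondecreasing $\Psi$ and suprema over any bounded set,
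$$\mathbb E\Psi\Big(\tfrac12\sup_x\Big|\sum_i\zeta_i|x_i|\Big|\Big)\le\mathbb E\Psi\Big(\sup_x\Big|\sum_i\zeta_ix_i\Big|\Big).$$
Jensen's inequality then replaces $\zeta$ by $\sqrt{\pi/2}\,G$. Hence $\mathbb E\Psi(f_1)\le\mathbb E\Psi(\mathcal N^*(6\lambda G))$.

For $f_2$, the matrix $UV^T$ is the average of the two matrices $\bar UO_1\operatorname{diag}(\mathrm{Id}_r,\pm\mathrm{Id}_{d-r})O_2^T\bar V^T$. Each has the law of $\bar UO\bar V^T$, with $O$ uniformly random and orthogonal. A $d\times d$ Gaussian matrix has polar decomposition $OS$, where $S$ is independent of $O$ and $\mathbb ES$ is a multiple of the identity of size at least $c\sqrt d$. By Jensen's inequality,
$$\mathbb E\Psi(f_2)\le\mathbb E\Psi\big(\mathcal N^*(C_1d^{-1/2}X)\big),\qquad X=\bar U\bar U^TG\bar V\bar V^T,$$
where $C_1$ is universal.

Apply Lemma 6.1 to $PG$ with $s=\sqrt{2\nu}$ and $\tau=\bar a/72$. For small $\nu$, its hypothesis holds and $s\le\tau$. Also, w.h.p. $\langle P^\perp G,H\rangle\le3\sqrt n\|P^\perp H\|_*$ for all $H$. So if $c_2$ is a small universal constant, then w.h.p. $\mathcal N^*(6\lambda G)\le\frac14$.

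Next apply the lemma to $X$ with $s=\nu$ and $\tau=c_3\sqrt\nu$, where $c_3=c_2\bar a/(20C_1)$. Its hypothesis again holds for small $\nu$. After multiplying by $C_1d^{-1/2}$, the coefficient of $\|H\|_1$ is at most $\lambda\bar a/4$. The coefficient of $\|P^\perp H\|_*$ is at most a universal constant times $\sqrt\nu/c_3^2$. So for small $\nu$, w.h.p. $\mathcal N^*(C_1d^{-1/2}X)\le\frac14$.

Since $\mathcal N^*\le\|\cdot\|_\infty/(\lambda\bar a)$, both Gaussian quantities have second moment $O(n^3)$. By the Cauchy–Schwarz inequality, the exceptional events contribute $o(1)$ to the expectations. ∎

## 7 Estimates for single votes

*Proof of Lemma 3.1.* Let $S$ be the sum of $\xi$ over the $\ell$ positions. Since $\mathbb Ee^{-tS}=e^{-\ell I}$, the upper bound is Markov's inequality.

For the lower bound, tilt the law by the density $e^{-tS+\ell I}$. Each summand then equals $1$ and $-1$ with the same probability $p\sqrt{\rho(1-\rho)}\,e^I$, which is at most $p/2$. By symmetry and Chebyshev's inequality, the event $-2\sqrt{\ell p}\le S\le0$ has tilted probability at least $3/8$. On this event the density is at most $e^{\ell I+2t\sqrt{\ell p}}$. ∎

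*Proof of Lemma 4.2.* In this proof, the constants do not depend on $\tau$ or $\eta$. Put $y=\|Y\|_\infty$, $u=t/y$ and $A=\{\beta\in B:|Y_\beta|\ge\eta\}$. The probability in question is at most $\mathbb Ee^{-u\Phi_B(Y)}$, which is a product over positions. Note that $u|Y_\beta|\le t$ for all $\beta$.

If $\beta\in A$, then $Y_\beta\chi(Y_\beta/\eta)=|Y_\beta|$. Since $\psi(G_\beta)$ is symmetric and bounded by $1+\gamma$, the factor at $\beta$ is at most $m(u|Y_\beta|)$. By (9), this is at most $e^{-J|Y_\beta|/y}$.

If $\beta\in B\setminus A$, then $uY_\beta^2/\eta\le t$, and the factor is at most
$$1-a\big(1-e^{-uY_\beta^2/\eta}\big)+b\big(\cosh(2uY_\beta)-1\big).$$
If $\beta\notin B$, the factor is at most
$$e^{-auY_\beta^2/\eta}\Big(1+b\big(\cosh(2uY_\beta)-1\big)\Big).$$
Both expressions are at most $\exp(-cpuY_\beta^2/\eta+Cpu^2Y_\beta^2)$. Since $u\le t/\tau$, the first term in the exponent dominates when $\eta$ is small. Therefore
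$$\Pr(\Phi_B(Y)\le0)\le\exp\Big(-\frac{J\|Y_A\|_1}{y}-\frac{cp\|Y_{A^c}\|_F^2}{\eta y}\Big). \tag{20}$$

Choose $\alpha$ with $|Y_\alpha|=y$. Since $Y\in T$, (6) gives
$$y=|\langle\phi_\alpha,Y\rangle|\le\nu y+\nu\|Y_A\|_1+\sqrt{2\nu}\,\|Y_{A^c}\|_F .$$
Put $\delta=\epsilon/20$. If the last term is at least $\delta y$, then the second term in the exponent of (20) has size at least $c\delta^2\tau p/(\eta\nu)$. Since $J\le Cp$, this exceeds $J/\nu$ when $\eta$ is small. Otherwise, $\|Y_A\|_1/y\ge(1-\delta-\nu)/\nu$.

In both cases, the probability is at most
$$e^{-(1-\delta-\nu)J/\nu}=(nr)^{-(1-\delta-\nu)(1+\epsilon/2)}.$$
Since $\nu\to0$, this is at most $(nr)^{-1-\epsilon/3}$ for large $n$. ∎
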